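\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage[round]{natbib}
\usepackage[colorlinks,linkcolor=black,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{Theorem*}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
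\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\KL}{\mathrm{KL}}
\DeclareMathOperator{\Loss}{Loss}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator*{\avg}{avg}

\title{Rates of estimation for high-dimensional cryo-EM}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\allowdisplaybreaks

\begin{abstract}
Cryo-electron microscopy (cryo-EM) seeks a three-dimensional volume from $N$
noisy tomographic projections in unknown orientations. We bound the error of
this problem explicitly in the resolution $K$, for Gaussian volumes with a flat
or slowly decaying spectrum. Let $\sigma^2\geq 1$ be the noise-to-signal ratio
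of a pixel at the highest frequency. Once $N\gtrsim\sigma^6+K\sigma^2$, up to a
factor $\log^2\sigma$ for an exactly flat spectrum, a polynomial-time estimator
attains relative squared error $O((\sigma^6+K\sigma^2)/N+1/K)$. The term
$K\sigma^2/N$ is incurred even when the orientations are known. Not knowing them
therefore costs at most an additive $\sigma^6$ images, however fine the
resolution. Lower bounds show that the rate $(\sigma^6+K\sigma^2)/N$ cannot be
improved when $\sigma^2\lesssim\sqrt K$ or $\sigma^2\gtrsim K^2$. The estimator
alternates refinement with frequency marching. Its errors do not compound,
because the linearized refinement step has a spectral gap that is uniform in the
resolution.
\end{abstract}

\tableofcontents

\section{Introduction}

Single-particle cryo-EM reconstructs a molecule from many very noisy
two-dimensional projections, whose orientations are not observed. A basic
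theoretical question is how many images are needed to reach a given resolution
\citep{singer2018,bendory2020}. For a generic volume of fixed dimension, uniform
orientations, and noise variance $\sigma^2\to\infty$, the answer is governed by
the third moment of the images and scales as $\sigma^6$
\citep{bandeira2023,fan2024,balanov2026}. These results leave open how the factor
in front of $\sigma^6$ depends on the dimension, which is very large in practice.

Dependence on the dimension has been studied in two simpler models, neither of
which has a projection. \citet{dou2024} treat multi-reference alignment (MRA) on
the circle. They find sharp rates for signals whose Fourier coefficients decay as
$k^{-\beta}$ with $\beta\in[0,\frac12)$, and they point to cryo-EM as the
motivating problem. \citet{liu2021} treat randomly perturbed functions on the
sphere. They obtain time and sample size that are quasi-polynomial in the
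dimension, and they name efficient algorithms in the presence of projections as a
major goal.

This paper treats the cryo-EM model itself, for the same range of $\beta$. The
Fourier transform of the volume is given on spherical shells of radii
$r=1,\ldots,K$. It has about $K^3$ parameters, and each image has about $K^2$
pixels. The volume is Gaussian, with amplitude $(K/r)^\beta$ on shell $r$, and
each pixel has noise variance $\sigma^2$. The flat case $\beta=0$ idealizes
Wilson statistics, the usual description of the spectrum of a protein at medium
and high resolution \citep{singer2021,gilles2022}. The loss is the squared error
up to rotation and reflection, relative to the size of the volume.

\begin{Theorem*}[Informal]
Let $\beta\in[0,\frac12)$ and $\sigma\geq1$, and let $K$ be large.
\begin{enumerate}[(a)]
\item (Every noise level) Suppose $N\gtrsim\sigma^6+K\sigma^2$, with $\sigma^6$
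replaced by $\sigma^6\log^2(2\sigma)$ if $\beta=0$. Then a polynomial-time
estimator satisfies, with probability $0.99$,
\[\Loss\lesssim\frac{\sigma^6+K\sigma^2}{N}+\frac1K.\]
\item (Low noise and high noise) If $\sigma^2\lesssim\sqrt K$ or
$\sigma^2\gtrsim K^2$, then every estimator satisfies, with probability $0.99$,
\[\Loss\gtrsim\min\left(\frac{\sigma^6+K\sigma^2}{N},\,1\right).\]
\end{enumerate}
\end{Theorem*}

\noindent The formal versions are Theorems \ref{thm:upper} and \ref{thm:lower}.
They say that in low noise the unknown orientations cost only a constant factor.
In high noise, when a whole image carries a bounded amount of signal, the sample
complexity is $\sigma^6$ with no dependence on the resolution. In both regimes
it is attained in polynomial time. For $\beta=0$ these two conclusions hold up to
the logarithmic factor in (a).

A count explains the result. For a flat spectrum, the third moment of the images
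at resolution $L$ has total signal-to-noise ratio $NL^3/\sigma^6$, and there are
$L^3$ unknowns. Every resolution is thus equally hard, and one can hope to start
at low resolution and work upward. The same count in MRA gives $NL^2/\sigma^6$
against $L$ unknowns, so there the low frequencies alone are much less
informative than the whole signal.

Two obstacles stand between this count and a proof. The first is that projection
mixes the invariants of different harmonic degrees, so that they cannot be read
off from the third moment one at a time. We do not try to separate them. We use
each radial shell once as a reference, and show that the mixed terms average out
over the shells. The state of the algorithm is then a single linear operator on
$L^2(\Sph)$, which evolves by a deterministic quadratic map plus a small error.

The second obstacle is that errors compound. A constant loss at each of
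$\log K$ scales would already cost a power of $K$. We show that the quadratic
map, used at a fixed resolution, contracts toward the truth modulo scaling and
rotation, at a rate independent of the resolution (Lemma \ref{lem:gap}). A
bounded number of refinements per scale then removes the loss. This spectral gap
is the main step of the paper.

\subsection{Further related literature}

\citet{kam1980} showed that the second moment of the images determines the volume
up to one orthogonal matrix in each harmonic degree. We use this fact to start
the algorithm and to prove the lower bound. \citet{fan2024} proved that three
moments identify a generic volume locally. \citet{balanov2026} proved global
identifiability under a condition on the numbers of shells, by a constructive
procedure, and listed its conditioning as an open question. Projected versions of
MRA are studied by \citet{weicht2026}, with exact moments. The high-dimensional
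sample complexity of MRA for a Gaussian signal is studied by \citet{romanov2021}.

Frequency marching for cryo-EM is due to \citet{barnett2017}, and raising the
resolution by a constant factor per step is the ``long stride'' of
\citet{liu2021}. Our update is a weighted backprojection, as in the
expectation-maximization (EM) algorithm used in practice \citep{scheres2012},
with a quadratic weight in place of the exponential one. Low-order expansions of
the likelihood underlie the analysis of \citet{fan2024} and the algorithm of
\citet{kreymer2026}.

The proof of the spectral gap uses the rigidity of common lines, which is also
behind the spectral method of \citet{singer2011} and \citet{hadani2011}. Its
reduction to the correlation between two of three vectors with a fixed sum
resembles the analysis of the Kac model by \citet{carlen2003}. Our lower bound
uses the $\chi^2$ expansion of \citet{bandeira2020}, whose dependence on the
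dimension was tracked for MRA by \citet{dou2024}.

\subsection{Outline}

Section \ref{sec:model} states the model and the theorems, and Section
\ref{sec:prelim} collects facts about slices of spherical harmonics. Section
\ref{sec:est} defines the estimator and proves the upper bound, given the
spectral gap. Section \ref{sec:gap} establishes the gap. Section \ref{sec:lower}
proves the lower bounds. The appendices contain the proofs of the lemmas.

\subsection{Notation}

The sphere $\Sph$, the circle $\T$, and the group $G=SO(3)$ carry their uniform
probability measures. Let $H=L^2(\Sph)$, on which $U\in O(3)$ acts by
$(Uh)(x)=h(U^{-1}x)$. The space $V_\ell$ of spherical harmonics of degree $\ell$
has dimension $d_\ell=2\ell+1$ and standard complex orthonormal basis
$Y_{\ell m}$. We write $\Pi_\ell$ and $\Pi_{\leq r}$ for the projections onto
$V_\ell$ and $V_{\leq r}=\bigoplus_{\ell\leq r}V_\ell$. The rotation by $\psi$
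about $e_3$ is $z_\psi$, and $x_\psi=z_\psi e_1$. For $\omega\in\R^3$, $e^\omega$
is the rotation by $|\omega|$ about $\omega$. The symbol $\|\cdot\|$ is the $L^2$
norm of a function or the Hilbert--Schmidt norm of an operator, and
$\|\cdot\|_\op$ is the operator norm. We write $m\equiv\ell$ when $|m|\leq\ell$
and $\ell+m$ is even. Constants $C,c>0$ may change from line to line and never
depend on $K,\sigma,N$ or the current resolution, unless we say so.

\section{Model and main results}\label{sec:model}

By the Fourier slice theorem, the transform of a projection is the restriction of
the transform of the volume to a plane through the origin. We work with the real
(Hartley) form of the transform, on spherical shells, as in the shell models of
\citet{bandeira2023} and \citet{balanov2026}. A volume is a tuple
$F=(F_1,\ldots,F_K)$ with $F_r\in V_{\leq r}$. The growth of the degree with the
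radius reflects the bounded support of a molecule. An image is
\begin{equation}\label{eq:model}
Y_{r,j}=F_r(Rx_{2\pi j/d_r})+\sigma\eps_{r,j},\qquad
r=1,\ldots,K,\quad j=1,\ldots,d_r,
\end{equation}
where $R$ is uniform on $G$ and unobserved, and the $\eps_{r,j}$ are independent
standard Gaussians. We observe $N$ independent images of the same volume.

Fix $\beta\in[0,\frac12)$. The volume is drawn once, as
\begin{equation}\label{eq:prior}
F_r=\Big(\frac Kr\Big)^\beta\frac{f_r}{r+1},\qquad
f_r\text{ independent standard Gaussian vectors in }V_{\leq r}.
\end{equation}
Then $F_r(x)$ has variance $(K/r)^{2\beta}$ at every $x$. The noise-to-signal
ratio of a pixel is $\sigma_r^2$ on shell $r$, where
$\sigma_r=\sigma(r/K)^\beta$, and it is $\sigma^2$ on the outermost shell. Both
$\beta$ and $\sigma$ are known.

The law of the images is unchanged when $F$ is rotated or reflected. We use the
loss
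\begin{equation}\label{eq:loss}
\Loss(\hat F,F)=\frac1{K^3}\min_{U\in O(3)}\sum_{r=1}^K(r+1)^2\|\hat F_r-UF_r\|^2
=\frac1{K^3}\min_{U\in O(3)}\sum_{r=1}^K\Big(\frac Kr\Big)^{2\beta}
\|\hat f_r-Uf_r\|^2,
\end{equation}
under which the estimate $\hat F=0$ has loss of order one. Probabilities below
are over both the volume and the images. Set
\[\Lambda=1\ \text{ if }\beta>0,\qquad
\Lambda=\log^2\big(2\min(\sigma,K)\big)\ \text{ if }\beta=0.\]

\begin{Theorem}[Upper bound at every noise level]\label{thm:upper}
Fix $\beta\in[0,\frac12)$ and $p\in(0,1)$. There are constants $C_0,C$ depending
only on $\beta,p$, and an estimator $\hat F$ that takes $NK^{O(1)}$ arithmetic
operations, with the following property. If $\sigma\geq1$ and
$N\geq C_0(\Lambda\sigma^6+K\sigma^2)$, then with probability at least $1-p$,
\[\Loss(\hat F,F)\leq C\left(\frac{\sigma^6+K\sigma^2}{N}+\frac1K\right).\]
\end{Theorem}

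\begin{Theorem}[Lower bounds]\label{thm:lower}
Fix $\beta\in[0,\frac12)$, $p\in(0,1)$, and $c_0>0$. There are constants $c,K_0>0$
depending only on these such that, for $K\geq K_0$, any $N\geq1$, and any
estimator $\hat F$, each of the following holds with probability at least $1-p$.
\begin{enumerate}[(a)]
\item For any $\sigma>0$, $\Loss(\hat F,F)\geq c\min(K\sigma^2/N,1)$. This remains
true if the orientations are observed.
\item If $\sigma^2\geq c_0K^2$, then $\Loss(\hat F,F)\geq c\min(\sigma^6/N,1)$.
\end{enumerate}
\end{Theorem}

\noindent In particular, suppose $1\leq\sigma^2\lesssim\sqrt K$ or
$\sigma^2\gtrsim K^2$. For any accuracy $\epsilon\in[C/K,\,c/\Lambda]$, the number
of images needed to achieve loss $\epsilon$ is of order
$(\sigma^6+K\sigma^2)/\epsilon$.

\begin{Remark}
We do not determine the optimal rate for $\sqrt K\ll\sigma^2\ll K^2$, and we do not
know whether the term $1/K$ or the factor $\Lambda$ can be removed. In that middle
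range the term $\sigma^6$ is still unavoidable for coarse-to-fine methods when
$\beta=0$. Indeed, the first $K'$ shells form an instance of the same model. So if
$K_0\leq K'\lesssim\sigma$, Theorem \ref{thm:lower}(b) shows that estimating these
shells from the first $K'$ rings of the images takes order $\sigma^6$ images. Our
constants are large, and we make no claim about the practical performance of the
estimator.
\end{Remark}

\section{Preliminaries}\label{sec:prelim}

\subsection{Slices of spherical harmonics}

The slice of $h\in H$ at orientation $R$ is $P_Rh(\psi)=h(Rx_\psi)$. On the equator,
$Y_{\ell m}(x_\psi)=\nu_{\ell m}e^{im\psi}$ with $\nu_{\ell m}$ real, and
$\nu_{\ell m}=0$ unless $m\equiv\ell$.

\begin{Proposition}\label{prop:nu}
For $m\equiv\ell$,
\begin{equation}\label{eq:nu}
1\leq\frac{d_\ell}{\sqrt{d_\ell^2-4m^2}}\leq\nu_{\ell m}^2
\leq\frac{d_\ell}{\sqrt{(\ell+1)^2-m^2}},
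\end{equation}
and $2/\nu_{\ell m}^2-\frac\pi2\sqrt{1-m^2/\ell^2}\to0$ uniformly in $m$ as
$\ell\to\infty$. Moreover, for $r\geq1$,
\begin{equation}\label{eq:slice}
\|P_R\Pi_{\leq r}\|_\op^2=\max_m\sum_{\ell\leq r}\nu_{\ell m}^2\leq4r.
\end{equation}
\end{Proposition}
\begin{proof}
Let $\gamma_k=4^{-k}\binom{2k}k$. The addition theorem and the Fourier series of
the Legendre polynomial give
$\sum_m\nu_{\ell m}^2e^{im\psi}=d_\ell\sum_{k=0}^\ell\gamma_k\gamma_{\ell-k}
e^{i(\ell-2k)\psi}$. Hence
$\nu_{\ell m}^2=d_\ell\gamma_{(\ell+m)/2}\gamma_{(\ell-m)/2}$. By induction
$2k+1\leq\gamma_k^{-2}\leq4k+1$, and by Stirling's formula
$\gamma_k^{-2}=\pi k+O(1)$. This gives the first two claims. The sum in
\eqref{eq:slice} is at most $\int_{|m|}^{r+1}2t(t^2-m^2)^{-1/2}dt\leq2(r+1)$.
\end{proof}

The angle between two independent uniform points of $\Sph$ has density
proportional to its sine. Hence, for integrable $b$,
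\begin{equation}\label{eq:pair}
\E_R\iint|\sin(\psi_1-\psi_2)|\,b(Rx_{\psi_1},Rx_{\psi_2})\,d\psi_1d\psi_2
=\frac2\pi\iint b(x,x')\,dx\,dx'.
\end{equation}

\subsection{Operator representation}

Rescaling ring $r$ of \eqref{eq:model} and interpolating by a trigonometric
polynomial, we obtain
\begin{equation}\label{eq:ring}
y_r=P_Rf_r+\eps_r\in L^2(\T).
\end{equation}
The $\eps_r$ are independent centered Gaussians, with covariance operators of norm
at most $2r\sigma_r^2$.

We identify a Hilbert--Schmidt operator $T$ on $H$ with its kernel in
$L^2(\Sph;H)$, so that $Th=\int T(x)h(x)\,dx$. Likewise $A\in L^2(\T;H)$ acts by
$Ay=\int A(\psi)y(\psi)\,d\psi$. Write $T_R(\psi)=T(Rx_\psi)$. Then
$\E_R\|T_R\|^2=\|T\|^2$. For any family $A^R\in L^2(\T;H)$ we have
$\langle\E_R[A^RP_R],T\rangle=\E_R\langle A^R,T_R\rangle$, and so
\begin{equation}\label{eq:back}
\|\E_R[A^RP_R]\|^2\leq\E_R\|A^R\|^2.
\end{equation}

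\section{Frequency-marching estimator}\label{sec:est}

The estimator is a sequence of steps. Each step uses current estimates of some
shells as references, weights the possible orientations of each image, and
backprojects the remaining rings. We analyze one step in Sections
\ref{sec:update}--\ref{sec:sampling} and chain the steps in Sections
\ref{sec:schedule}--\ref{sec:proofupper}. Lemmas stated without proof are proved
in Appendix \ref{app:est}, except for Lemma \ref{lem:gap}.

\subsection{The update}\label{sec:update}

Fix $\eta\in(0,\frac13]$ and an integer $M\geq1$, to be chosen in Lemma
\ref{lem:gap}. For an integer \emph{level} $L\geq1$, let
\[B_L=\{\ell:\eta^2L\leq\ell\leq L\},\qquad H_L=\bigoplus_{\ell\in B_L}V_\ell,\]
and let $I_L$ be the projection onto $H_L$. Define
\begin{gather*}
\phi(t)=e^{-t^2/2\eta^2}\1\{\eta^2\leq t\leq1\},\qquad
k_\ell=\frac{\pi d_\ell\,\phi(\ell/L)}{L^3},\\
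u^\ell=\sum_{m\equiv\ell}\frac{2Y_{\ell m}}{\nu_{\ell m}},\qquad
u_L=\sum_{\ell\in B_L}k_\ell u^\ell .
\end{gather*}
The function $u_L$ is real, and $k_\ell\asymp L^{-2}$ on $B_L$. It plays the role
of the ramp filter of tomography. For $h\in H$, $g,g_1,g_2\in L^2(\T;H)$, and
$Q\in G$, set
\begin{gather*}
W_Qh(\psi)=\langle h,Qz_\psi u_L\rangle,\qquad
\cV_Lg(Q)=\int\langle g(\psi),Qz_\psi u_L\rangle\,d\psi,\\
w_\chi[g_1,g_2](Q)=\iint\chi(\psi_1-\psi_2)\,
\langle g_1(\psi_1),Qz_{\psi_1}u_L\rangle
\langle g_2(\psi_2),Qz_{\psi_2}u_L\rangle\,d\psi_1d\psi_2.
\end{gather*}
Unless stated otherwise, $\chi(\psi)=1-\cos^{2M}\psi$. This cutoff removes nearly
parallel pairs of rays. It satisfies $\chi^2\leq M|\sin\psi|$, and its Fourier
coefficients have absolute sum at most $2$.

A step has a \emph{type} $(L,L')$ with $2\leq L\leq L'\leq3L/2$. Its inputs are a
batch of $n$ images, two disjoint groups $\cS_1,\cS_2$ of $S$ reference shells with
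radii at least $L$, and an estimate $\hat f_s\in H_L$ for each reference shell.
\begin{enumerate}
\item For each image, form $g_i(\psi)=S^{-1}\sum_{s\in\cS_i}y_s(\psi)\hat f_s$ for
$i=1,2$, and the weight $w=w_\chi[g_1,g_2]$.
\item For each image, form $A=D^{-1}\cV_{L'}^*w$, that is,
$A(\psi)=D^{-1}\int w(Q)\,Qz_\psi u_{L'}\,dQ$. The deterministic normalization $D$
is defined in Section \ref{sec:pop}.
\item For any other shell $r$, output the average $\hat f_r'\in H_{L'}$ of $Ay_r$
over the batch.
\end{enumerate}
Here $\cV_Lg_i(Q)$ correlates the image with a filtered slice of the references at
orientation $Q$, and $w$ is essentially the product of two such correlations.

Two properties are used throughout. First, by \eqref{eq:ring},
\begin{equation}\label{eq:linear}
\hat f'_r=T'f_r+Z'_r,\qquad T'=\avg_{\text{batch}}AP_R,\qquad
Z_r'=\avg_{\text{batch}}A\eps_r,
\end{equation}
with one operator $T'$ for all $r$. Second, the step is \emph{equivariant}:
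replacing every $\hat f_s$ by $\lambda U\hat f_s$, with $\lambda>0$ and
$U\in O(3)$, replaces $A$ by $\lambda^2UA$. For $U\in G$ this is the change of
variable $Q\mapsto UQ$. For a reflection, use also that the mirror in the
equatorial plane fixes $u_L$ and commutes with $z_\psi$.

\begin{Lemma}\label{lem:filter}
For a constant $C$ depending only on $\eta$:
\begin{enumerate}[(a)]
\item $\|u_L\|^2\leq CL^{-2}$, $\ \|W_Qh\|^2\leq CL^{-3}\|h\|^2$, and
$\|\cV_Lg\|^2\leq CL^{-5}\|g\|^2$.
\item For any bounded $\chi$,
$\ \|w_\chi[g_1,g_2]\|^2\leq CL^{-7}\iint\chi(\psi_1-\psi_2)^2
\|g_1(\psi_1)\|^2\|g_2(\psi_2)\|^2\,d\psi_1d\psi_2$.
\item $\iiint|\sin(\psi_1-\psi_2)|\,W_Qh_1(\psi_1)^2\,W_Qh_2(\psi_2)^2\,
d\psi_1d\psi_2dQ\leq CL^{-8}\|h_1\|^2\|h_2\|^2$.
\end{enumerate}
\end{Lemma}

\subsection{The population update}\label{sec:pop}

Let $\cH_L=L^2(\Sph;H_L)$ be the Hilbert--Schmidt operators with range in $H_L$. If
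$\hat f_s=Tf_s$, then $g_i$ has mean approximately $T_R$. This leads to the
symmetric bilinear map
\[\tilde\cQ_\chi(T_1,T_2)=\E_R\Big[\big(\cV_{L'}^*w_\chi[T_{1,R},T_{2,R}]\big)P_R\Big]
\in\cH_{L'}.\]
It is equivariant as above, and
$\tilde\cQ_\chi(T_1U,T_2U)=\tilde\cQ_\chi(T_1,T_2)U$ for $U\in G$. So
$D:=\tilde\cQ_\chi(I_L,I_L)$ commutes with rotations, and by Schur's lemma
$D=\sum_{\ell\in B_{L'}}D_\ell\Pi_\ell$. We set $\cQ=D^{-1}\tilde\cQ_\chi$, so that
$\cQ(I_L,I_L)=I_{L'}$. Let $D^0$ be defined like $D$, with $\chi\equiv1$.

\begin{Lemma}\label{lem:D}
For constants $c,C$ depending only on $\eta$, every type $(L,L')$, and every
$\ell\in B_{L'}$, we have $cL^{-5}\leq D_\ell^0\leq CL^{-5}$. Moreover
$L^5\|D-D^0\|_\op\to0$ as $M\to\infty$, uniformly over all types.
\end{Lemma}

For large $M$, it follows from \eqref{eq:pair}, \eqref{eq:back}, and Lemma
\ref{lem:filter}(a,b) that
\begin{equation}\label{eq:bilinear}
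\|\cQ(T_1,T_2)\|\leq C\sqrt M\,L^{-1}\|T_1\|\|T_2\|.
\end{equation}
We measure relative error by the inner product
$\langle T,T'\rangle_L=L^3\langle T,D^0T'\rangle$ on $\cH_L$, with $D^0$ of type
$(L,L)$. By Lemma \ref{lem:D}, $\|T\|_L\asymp\|T\|/L$.

For type $(L,L)$, the derivative of $T\mapsto\cQ(T,T)$ at $I_L$ is
$\cL=2\cQ(\cdot,I_L)$. Equivariance gives $\cL I_L=2I_L$, and $\cL(XI_L)=XI_L$ for
every infinitesimal rotation $X$. These directions span a four-dimensional space
$\cN_L$. They change only the scale and orientation of the estimate. Let
$\Pi^\perp$ be the projection onto the orthogonal complement of $\cN_L$ for
$\langle\cdot,\cdot\rangle_L$. The next lemma says that all other errors contract.

\begin{Lemma}[Spectral gap]\label{lem:gap}
There is $\eta\in(0,\frac13]$ such that for all sufficiently large $M$ the
following holds, with universal constants $L_{\mathrm{gap}}$ and $c_1\in(0,1)$. For
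all $L\geq L_{\mathrm{gap}}$ and $E\in\cH_L$,
\[\|\Pi^\perp\cL E\|_L\leq(1-c_1)\|E\|_L.\]
\end{Lemma}

\noindent This is proved in Section \ref{sec:gap}. For the rest of this section,
$\eta$ and a large $M$ are fixed.

\subsection{Sampling error}\label{sec:sampling}

\begin{Lemma}\label{lem:step}
Consider a step whose reference radii are at most $r_*$, and put
$\vartheta=r_*/S$ and $\bar\sigma=\max(1,\sigma_{r_*})$. Suppose
$\hat f_s=Tf_s+Z_s$, where $T$ and the $Z_s$ are deterministic,
$\|T\Pi_{\leq r_*}-I_L\|\leq L$, and $\avg_s\|Z_s\|^2\leq L^2$. Let
$\bar T_i=T\avg_{s\in\cS_i}\Pi_{\leq s}$. Then, in expectation over the reference
shells and the batch, for every non-reference shell $r$,
\begin{align}
L^{-2}\,\E\big\|\big(T'-\cQ(\bar T_1,\bar T_2)\big)\Pi_{\leq r}\big\|^2
&\leq C\vartheta^2\left[\frac1L+\frac rn\Big(1+\frac{\bar\sigma^4}L\Big)\right],
\label{eq:stepT}\\
L^{-2}\,\E\|Z_r'\|^2&\leq C\vartheta^2\,\frac{r\sigma_r^2}n
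\Big(1+\frac{\bar\sigma^4}L\Big).\label{eq:stepZ}
\end{align}
The first bound holds for every $r\geq1$. In it, the term $1/L$ may be replaced by
$C'S^{-1/2}$, where $C'$ depends only on $L$ and an upper bound for $\vartheta$.
\end{Lemma}

\noindent When $r\asymp S\asymp L$, the bound \eqref{eq:stepZ} is of order
$(\bar\sigma^6+L\bar\sigma^2)/n$. This is the source of the rate. The term $1/L$
accounts for the mixing of harmonic degrees by the projection.

\subsection{The full procedure}\label{sec:schedule}

The procedure depends on large constants $q,L_*,r_0,C_0$, chosen in this order. We
may assume that $K$ exceeds a large constant, since otherwise $\hat F=0$ satisfies
Theorem \ref{thm:upper}. The levels are $K,\lceil2K/3\rceil,\ldots,2$, each obtained
from the previous one by $L\mapsto\lceil2L/3\rceil$. For a level $L<K$, the next
larger level $L^+$ lies in $[5L/4,3L/2]$.

Shell $r$ has \emph{class} $K-r\bmod3$. We make two runs, $j=1,2$. Run $j$ takes
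its references from class $j$ and estimates the other two classes. Every step uses
new images and new reference shells, whose estimates are outputs of the preceding
step.\\

{\bf Low phase.} Two initial steps, described in Appendix \ref{app:low}, produce
estimates at level $2$. We then take one step of type $(L,L^+)$ for each level
$L\leq L_*$. All references have $r\in(r_0,2r_0]$ and $K-r\equiv j\pmod6$, and the
groups have size $\lfloor r_0/(100L_*)\rfloor$.\\

{\bf High phase.} For each level $L\in(L_*,K)$ we take $q$ steps of type $(L,L)$ and
one step of type $(L,L^+)$. The references have $r\in(L,L^+]$ and
$K-r\equiv j+3\pmod6$, and the groups have size $\lfloor L/(100(q+1))\rfloor$. Let
$\hat f_r^{(L)}$ be the output of the last of these steps. We reserve one more such
shell $s$ to estimate its scale, by
\[\hat\lambda_L=\|\Pi'\hat f_s^{(L)}\|/\sqrt{\Tr\Pi'},\qquad
\Pi'=\sum_{L/2\leq\ell\leq L}\Pi_\ell .\]

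{\bf Output.} For $r$ outside class $j$, the run returns
\[\hat f_r=\Pi_{\leq r}\sum_{L\in(L_*,K)}\ \sum_{L<\ell\leq L^+}
\Pi_\ell\hat f_r^{(L)}/\hat\lambda_L,\]
where the outer sum is over levels.\\

{\bf Batch sizes.} Let step $t$ have input level $L_t$, with $L_t=1$ for the two
initial steps. Put $\bar\sigma_t=\max(1,\sigma_{L_t})$ and
$b_t=\bar\sigma_t^6+L_t\bar\sigma_t^2$. Step $t$ receives
\[n_t=\left\lceil cN\left(\frac{\sqrt{b_t}}{\sum_s\sqrt{b_s}}
+\sqrt{\frac{L_t}K}\right)\right\rceil\]
images. For a small constant $c$, the total is at most $N/2$. We have
$\sum_t\sqrt{b_t}\leq C(\sqrt\Lambda\,\sigma^3+\sqrt K\sigma)$. For $\beta>0$ this
follows by summing geometric series. For $\beta=0$, use
$\sigma^3\leq\sqrt{L_t}\,\sigma$ when $L_t\geq\sigma^4$. Writing
$\delta^2=(\sigma^6+K\sigma^2)/N+1/K$, we conclude that
\begin{equation}\label{eq:batch}
\sum_t\frac{b_t}{n_t}\leq\frac C{C_0},\qquad
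\frac1{L_t}+\frac{b_t}{n_t}\leq C\delta^2\frac K{L_t}.
\end{equation}

\begin{Lemma}\label{lem:low}
Fix $q$, $L_*$, and $\epsilon>0$. For $r_0$ large enough and then $C_0$ large enough,
the following holds. The low phase outputs estimates $Tf_s+Z_s$ at the first high
level $L$, and determines $U\in O(3)$, such that with probability at least
$1-\epsilon$,
\[\Delta_0^2:=\|U^{-1}T\Pi_{\leq L^+}-I_L\|_L^2+L^{-2}\avg_s\|Z_s\|^2\leq\epsilon^2.\]
The average is over the references of the first high step. The triple $(T,Z,U)$
depends only on the reference shells, orientations, and noise of the low phase.
\end{Lemma}

\subsection{Proof of Theorem \ref{thm:upper}}\label{sec:proofupper}

\begin{Proposition}\label{prop:run}
For any $p>0$ the constants can be chosen so that each run has the following
property. There are an event $\cE$ of probability at least $1-p$ and a random
$U\in O(3)$ such that $\E[\1_\cE\|\hat f_r-Uf_r\|^2]\leq CK^2\delta^2$ for all $r$
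outside class $j$.
\end{Proposition}
\begin{proof}
Number the high steps $t=1,\ldots,t_*$, and put $L_0=L_1$. Let $r_t\leq3L_t/2$ be the
largest reference radius of step $t$, with $r_{t_*+1}=K$. Let $\cF_t$ be generated by
the reference shells, orientations, and noise of all earlier steps. By
\eqref{eq:linear}, the inputs of step $t$ are $T_tf_s+Z_{t,s}$, where $T_t$ and
$Z_{t,s}$ are $\cF_t$-measurable and the $f_s$ are independent of $\cF_t$. We
construct $\cF_t$-measurable $\lambda_t>0$ and $U_t\in O(3)$, and track
\[E_t=(\lambda_tU_t)^{-1}T_t\Pi_{\leq r_t}-I_{L_t},\qquad e_t=\|E_t\|_{L_t}.\]
Start with $\lambda_1=1$ and with $U_1$ from Lemma \ref{lem:low}, so that
$e_1\leq\Delta_0$.

\emph{The recursion.} Multiply the inputs of step $t$ by $(\lambda_tU_t)^{-1}$. This
multiplies the outputs by $(\lambda_t^2U_t)^{-1}$. With $T',Z',\bar T_i$ referring to
this normalized step, define
\[\Delta_t^2=L_t^{-2}\Big(\big\|\big(T'-\cQ(\bar T_1,\bar T_2)\big)
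\Pi_{\leq r_{t+1}}\big\|^2+\avg_s\|Z_s'\|^2\Big).\]
The average is over the references of step $t+1$, and is zero for $t=t_*$. We have
$\bar T_i=I_{L_t}+E^{(i)}$ with $\|E^{(i)}\|_{L_t}\leq e_t$. Suppose that $e_t$ and
$\Delta_t$ are below a small constant.

For a step that raises the level, take $\lambda_{t+1}=\lambda_t^2$ and $U_{t+1}=U_t$.
Then \eqref{eq:bilinear} gives
\begin{equation}\label{eq:up}
e_{t+1}\leq C_2(e_t+\Delta_t)
\end{equation}
for a universal constant $C_2$. For a step of type $(L,L)$,
\[\cQ(\bar T_1,\bar T_2)=I_L+\cL\frac{E^{(1)}+E^{(2)}}2+\cQ(E^{(1)},E^{(2)}).\]
Right multiplication by $\Pi_{\leq r_{t+1}}$ is an orthogonal projection that fixes
$\cN_L$, so it commutes with $\Pi^\perp$. By Lemma \ref{lem:gap} and
\eqref{eq:bilinear}, $T'\Pi_{\leq r_{t+1}}=I_L+E'$ with
\[\|E'\|_L\leq C(e_t+\Delta_t),\qquad
\|\Pi^\perp E'\|_L\leq(1-c_1)e_t+C(e_t^2+\Delta_t).\]
Write $E'=aI_L+XI_L+\Pi^\perp E'$, with $X$ an infinitesimal rotation. The three
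terms are orthogonal, and $\|XI_L\|_L\asymp L|X|\asymp\|XI_L\|_\op$. Hence
$|a|+L|X|\leq C\|E'\|_L$, and
\[(1+a)^{-1}e^{-X}(I_L+E')=I_L+\Pi^\perp E'+O(\|E'\|_L^2).\]
Taking $\lambda_{t+1}=\lambda_t^2(1+a)$ and $U_{t+1}=U_te^X$, we obtain
\begin{equation}\label{eq:same}
e_{t+1}\leq(1-c_1/2)e_t+C\Delta_t,\qquad
\|U_{t+1}-U_t\|_\op\leq C(e_t+\Delta_t)/L_t,
\end{equation}
where the last norm is that of $3\times3$ matrices.

Choose $q$ with $C_2(1-c_1/2)^q\leq\frac12$. One full level then halves the inherited
error, while the level grows by a factor of at most $3/2$. Let
$\cE_t=\{\Delta_s\leq\epsilon\text{ for all }0\leq s<t\}\in\cF_t$. For small
$\epsilon$, induction using \eqref{eq:up} and \eqref{eq:same} shows that on $\cE_t$
\begin{equation}\label{eq:et}
e_t\leq C\sum_{s<t}(L_s/L_t)^{3/2}\Delta_s\leq C'\epsilon,
\end{equation}
and that the hypotheses of Lemma \ref{lem:step} hold given $\cF_t$. Here $\vartheta$
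is bounded in terms of $q$. That lemma yields
\begin{equation}\label{eq:Delta}
\E[\1_{\cE_t}\Delta_t^2]\leq C(1/L_t+b_t/n_t).
\end{equation}

\emph{The good event.} The constants so far do not depend on $\epsilon,L_*,r_0,C_0$.
Choose $L_*\geq L_{\mathrm{gap}}$, then $r_0$, then $C_0$, so that Lemma \ref{lem:low}
applies and, by \eqref{eq:batch}, $\sum_t(1/L_t+b_t/n_t)\leq\epsilon^3$. Markov's
inequality gives $\P[\cE_{t_*+1}^c]\leq C\epsilon$. By \eqref{eq:et} and
\eqref{eq:Delta}, $\sum_t\E[\1_{\cE_t}e_t^2]\leq C\epsilon^2$.

Let $t$ be the step of type $(L,L^+)$. A shell $r$ that has not served as a reference
is independent of $T'$. So Lemma \ref{lem:step} and \eqref{eq:bilinear} give
\begin{equation}\label{eq:shell}
\E\Big[\1_{\cE_t}\big\|\lambda_{t+1}^{-1}\hat f_r^{(L)}-U_{t+1}I_{L^+}f_r\big\|^2\Big]
\leq CL^2\left(\E[\1_{\cE_t}e_t^2]+\frac1L+\frac{r\max(1,\sigma_r^2)}{n_t}
\Big(1+\frac{\bar\sigma_t^4}L\Big)\right).
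\end{equation}
Apply this to the reserved shell. Since $\Tr\Pi'\asymp L^2$ and $\|\Pi'f_s\|$ is within
$O(1)$ of $\sqrt{\Tr\Pi'}$ in mean square,
\begin{equation}\label{eq:scale}
\E\big[\1_{\cE_t}(\hat\lambda_L/\lambda_{t+1}-1)^2\big]
\leq C\big(\E[\1_{\cE_t}e_t^2]+1/L+b_t/n_t\big).
\end{equation}
These bounds sum to at most $C\epsilon^2$. Let $\cE$ be the event that $\cE_{t_*+1}$
holds and every ratio $\hat\lambda_L/\lambda_{t+1}$ is at least $\frac12$. Then
$\P[\cE^c]\leq C\epsilon\leq p$ for small $\epsilon$.

\emph{The rate.} Constants may now depend on $L_*$. By \eqref{eq:batch},
\eqref{eq:et}, \eqref{eq:Delta}, and Minkowski's inequality,
\[\E[\1_{\cE_t}(e_t^2+\Delta_t^2)]\leq C\delta^2K/L_t.\]
Let $U=U_{t_*+1}$, and fix $r$ outside class $j$. The error of $\hat f_r$ in degrees
$(L,L^+]$ has three sources.

The first is \eqref{eq:shell}. Since $r\leq K$ and $n_t\geq cN\sqrt{L/K}$, it is at most
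$CK^2\delta^2\sqrt{L/K}$. The second is the error of scale. By \eqref{eq:scale} and the
independence of $f_r$ from $\hat\lambda_L/\lambda_{t+1}$, it contributes at most
$CL^2\cdot\delta^2K/L$. The third is the difference between $U_{t+1}$ and $U$. Summing
\eqref{eq:same} over later steps gives
$\E[\1_\cE L^2\|U_{t+1}-U\|_\op^2]\leq C\delta^2K/L$. The operator $U_{t+1}-U$ has norm
at most $CL\|U_{t+1}-U\|_\op$ on $V_{\leq L^+}$, and $f_r$ is independent of it. So this
also contributes at most $CKL\delta^2$.

The sum over levels is geometric and at most $CK^2\delta^2$. The degrees up to the first
high level, which we discard, add a constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Write $\|f\|_{(i)}^2$ for the sum of $(K/r)^{2\beta}\|f_r\|^2$ over class $i$. Since
$\beta<\frac12$, the weights sum to at most $CK$. By Proposition \ref{prop:run} and
Markov's inequality, with probability at least $1-p/2$ the two runs satisfy
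\[\|\hat f^j-U^jf\|_{(i)}^2\leq CK^3\delta^2\qquad\text{for }j=1,2\text{ and }i\neq j.\]
Choose $\hat U$ in a $K^{-3}$-net of $O(3)$ to minimize
$\|\hat U\hat f^2-\hat f^1\|_{(0)}$. Return $\hat f^1$ on classes $0$ and $2$, and
$\hat U\hat f^2$ on class $1$. With probability $1-o(1)$ as $K\to\infty$, we have
$\|f\|_{(i)}^2\leq CK^3$ for all $i$, and the mesh of the net is then negligible. So
$V=(U^1)^{-1}\hat UU^2$ satisfies $\|Vf-f\|_{(0)}^2\leq CK^3\delta^2$. It remains to prove
the same bound on class $1$.

For fixed $V$, the map $f\mapsto\|Vf-f\|_{(i)}$ is $2K^\beta$-Lipschitz. By Gaussian
concentration and a union bound over the net, with probability $1-o(1)$ it is within
$CK^\beta\sqrt{\log K}$ of its root mean square, for all $V\in O(3)$ and all $i$. The mean
square is the sum of $(K/r)^{2\beta}\|(V-\Id)\Pi_{\leq r}\|^2$ over class $i$. Pairing
shell $r$ of class $1$ with shell $r+1$ of class $0$ shows that it is at most twice as
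large on class $1$ as on class $0$. Hence
$\|Vf-f\|_{(1)}^2\leq C\|Vf-f\|_{(0)}^2+CK^2\leq CK^3\delta^2$, which proves the bound on
the loss.

Every integral over $G$ in the algorithm, including those defining $D$, has a polynomial
integrand of degree $O(K)$. It is computed exactly by a quadrature rule with $O(K^3)$
nodes. Integrals over $\T$ are finite sums of Fourier coefficients, and the net has
$O(K^9)$ points. This gives the running time.
\end{proof}

\section{Spectral gap of the refinement step}\label{sec:gap}

Throughout this section the type is $(L,L)$. We first drop the cutoff. Let
$\cL^0=2(D^0)^{-1}\tilde\cQ_1(\cdot,I_L)$, where the subscript means $\chi\equiv1$. The
function $\cV_L[(I_L)_R](Q)$ depends only on $R^{-1}Q$, and we call it
$\kappa_L(R^{-1}Q)$. Then
\begin{equation}\label{eq:form}
\langle E,\cL^0E\rangle_L=2L^3\,\E_R\int\kappa_L(Q)\,\big|\cV_LE_R(RQ)\big|^2\,dQ,
\end{equation}
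and $\cL^0$ is self-adjoint for $\langle\cdot,\cdot\rangle_L$. The proofs of the two
lemmas below are in Appendix \ref{app:gap}.

\subsection{An inequality for Gaussian vectors}

For large $L$, an error $E$ acts on a wave packet at a point $x\in\Sph$, with angular
momentum $LJ\perp x$, roughly as multiplication by a number $a(x,J)$. An image with
normal $\bn$ sees such packets only at the two points $x$ orthogonal to $\bn$ and $J$.
The third moment couples three packets whose angular momenta add up to zero. The ramp
filter and the Gaussian profile $\phi$ were chosen so that these momenta are
approximately Gaussian and independent of $\bn$. This leads to the following inequality.

\begin{Lemma}\label{lem:gauss}
Let $\bn$ be uniform on $\Sph$. Independently, let $J,J'$ be jointly Gaussian standard
vectors in $\R^3$ with $\E[J'J^\top]=\frac12\Id$. Let $a(\bn,J)$ be square-integrable and
depend on $\bn$ only through the plane spanned by $\bn$ and $J$. If $a$ is orthogonal to
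$1,J_1,J_2,J_3$, then for a universal constant $c_*\in(0,1)$,
\[2\,\E\big[a(\bn,J)\overline{a(\bn,J')}\big]\leq(1-c_*)\,\E|a(\bn,J)|^2.\]
\end{Lemma}

\noindent The condition on the plane is essential. Without it, a function $b(\bn)$ would
give ratio $2$, and a function $\omega(\bn)\cdot J$ would give ratio $1$. These are errors
that rescale or rotate each image separately. The condition expresses that different
images share common lines, and it excludes both.

\subsection{Passage to finite resolution}

For a bounded self-adjoint operator $B$, let $\mu_5(B)$ be the infimum, over subspaces of
codimension at most $4$, of the supremum of $\langle v,Bv\rangle$ over unit vectors $v$ in
the subspace.

\begin{Lemma}\label{lem:limit}
There are $\eta\in(0,\frac13]$ and $L_{\mathrm{gap}}$ such that for all
$L\geq L_{\mathrm{gap}}$, we have $\mu_5(\cL^0)\leq1-c_*/4$ and $\cL^0\succeq-\frac12$.
\end{Lemma}

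\noindent The spaces $\cH_L$ vary with $L$, so the operators cannot converge directly. We
write \eqref{eq:form} approximately as $\cA_L^*\cM\cA_L$, where $\cM$ acts on a space that
does not depend on $L$. We then show that $\cA_L\cA_L^*$ converges in operator norm, which
controls the whole spectrum.

\subsection{Proof of Lemma \ref{lem:gap}}

Take $\eta$ and $L_{\mathrm{gap}}$ from Lemma \ref{lem:limit}. By equivariance, $\cN_L$ is
spanned by four eigenvectors of $\cL^0$ with eigenvalues $2,1,1,1$. If some unit
$E\perp\cN_L$ had $\langle E,\cL^0E\rangle_L>1-c_*/4$, then $E$ and $\cN_L$ would span a
five-dimensional space contradicting the bound on $\mu_5$. Hence
$\|\Pi^\perp\cL^0\|_\op\leq1-c_*/4$ in the norm $\|\cdot\|_L$.

The kernel of $I_L$ satisfies $\|I_L(x)\|\leq CL$, and $\int(1-\chi)^2\leq CM^{-1/2}$. So
\eqref{eq:back} and Lemma \ref{lem:filter}(a,b) give
\[\|\tilde\cQ_\chi(E,I_L)-\tilde\cQ_1(E,I_L)\|\leq CM^{-1/4}L^{-5}\|E\|,\qquad
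\|\tilde\cQ_1(E,I_L)\|\leq CL^{-5}\|E\|,\]
with $C$ depending only on $\eta$. Together with Lemma \ref{lem:D}, this shows that
$\|\cL-\cL^0\|_\op\to0$ as $M\to\infty$, uniformly in $L$. The lemma follows with
$c_1=c_*/8$.\qed

\section{Lower bounds}\label{sec:lower}

We perturb the volume in a way that preserves both its law and the first two moments of
the images. Let $\Omega=\bigoplus_{\ell\geq1}\Omega_\ell$, where $\Omega_\ell$ is an
antisymmetric operator on $V_\ell$ with $\|\Omega_\ell\|_\op\leq1$, and let $\Omega$ vanish
on $V_0$. It acts on all shells at once. If $g=(g_r)$ has the law of $f$ in
\eqref{eq:prior}, then so does $e^{\epsilon\Omega}g$. Let $p_g$ be the law of one image of
the volume $g$. The following lemma is proved in Appendix \ref{app:lower}.

\begin{Lemma}\label{lem:KL}
For such $\Omega$, any $\epsilon>0$, and $K\geq K_0$,
\[\E_g\,D_\KL(p_{e^{\epsilon\Omega}g}\,\|\,p_g)\leq C\epsilon^2K^2/\sigma^2,\]
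and the same holds if the orientation is observed with the image. If $\sigma^2\geq c_0K^2$,
then also
\[\E_g\,D_\KL(p_{e^{\epsilon\Omega}g}\,\|\,p_g)\leq C\epsilon^2K^3/\sigma^6.\]
Here $C$ and $K_0$ depend only on $\beta$ and $c_0$.
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $\mathcal D$ be the set of degrees $\ell\leq K/100$ with $\ell\equiv1\pmod4$. Take
$\Omega_\ell=0$ outside $\mathcal D$. For $\ell\in\mathcal D$, let $\Omega_\ell$ be an
antisymmetric matrix with off-diagonal entries $\pm1/(C\sqrt K)$. There are order $K^3$
free signs. By the usual bound on the norm of a random sign matrix, at least half of all
sign patterns satisfy $\|\Omega\|_\op\leq1$ when $C$ is large. Greedy selection among these
gives a family $\mathcal W$ with $\log|\mathcal W|\geq cK^3$, any two members of which
differ in a quarter of the signs. Thus $\|\Omega-\Omega'\|^2\geq cK^2$ for distinct members.
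For $\epsilon\leq\frac14$, the exponential series shows that $O=e^{\epsilon\Omega}$ and
$O'=e^{\epsilon\Omega'}$ satisfy
$\|O-O'\|\geq\frac\epsilon2\|\Omega-\Omega'\|$.

With probability at least $1-Ke^{-cK}$, the Wishart matrix
$\sum_{r>K/2}(\Pi_\ell g_r)(\Pi_\ell g_r)^\top$ has smallest eigenvalue at least $cK$ on
$V_\ell$, for every $\ell\leq K/100+2$. Write $U_\ell$ for the action of $U\in O(3)$ on
$V_\ell$. Its eigenvalues are among those of $U_{\ell+2}$, with multiplicity, so
$\|U_\ell-\Id\|\leq\|U_{\ell+2}-\Id\|$. The degrees $\ell+2$ are unperturbed. Hence on this
event the loss between the volumes $Og$ and $O'g$ is at least
\[\frac c{K^2}\min_U\sum_{\ell\in\mathcal D}\Big(\|O_\ell-U_\ell O'_\ell\|^2
+\|U_{\ell+2}-\Id\|^2\Big)\geq\frac c{2K^2}\|O-O'\|^2\geq c'\epsilon^2.\]

Now draw $\Omega$ uniformly from $\mathcal W$, independently of $g$, and let
$f=e^{\epsilon\Omega}g$. This volume has the law \eqref{eq:prior}. The square root of the
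loss obeys the triangle inequality, so on the event above, an estimate with loss below
$c'\epsilon^2/4$ determines $\Omega$ given $g$. By Fano's inequality, applied conditionally
on $g$,
\[\P\big[\Loss(\hat F,F)<c'\epsilon^2/4\big]\leq Ke^{-cK}
+\frac{N\,\E D_\KL(p_f\|p_g)+\log2}{cK^3}.\]
By Lemma \ref{lem:KL}, this is at most $p$ for large $K$ when $\epsilon^2$ is a small multiple
of $\min(K\sigma^2/N,1)$ in case (a), or of $\min(\sigma^6/N,1)$ in case (b).
\end{proof}

\appendix

\section{Proofs for the frequency-marching estimator}\label{app:est}

\subsection{Bounds for the filter}

\begin{proof}[Proof of Lemma \ref{lem:filter}]
(a) The first bound follows from $k_\ell\leq CL^{-2}$ and $\nu_{\ell m}^2\geq1$. At the
identity, $W$ maps $Y_{\ell m}$ to $(2k_\ell/\nu_{\ell m})e^{im\psi}$ for $m\equiv\ell$, and to
zero otherwise. So $\|W_Q\|_\op^2\leq\sum_\ell4k_\ell^2\leq CL^{-3}$. With
$g^m=\int g(\psi)e^{im\psi}d\psi$, Schur orthogonality gives
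\[\|\cV_Lg\|^2=\sum_{\ell\in B_L}\sum_{m\equiv\ell}\frac{4k_\ell^2}{d_\ell\nu_{\ell m}^2}
\|\Pi_\ell g^m\|^2\leq CL^{-5}\|g\|^2.\]

(b) Apply $\cV_L\otimes\cV_L$ to $\chi(\psi_1-\psi_2)\,g_1(\psi_1)\otimes g_2(\psi_2)$. The
result $\Phi(Q_1,Q_2)$ has squared norm at most $CL^{-10}$ times the double integral in the
statement, and $w_\chi(Q)=\Phi(Q,Q)$. As a function of $Q_2$, $\Phi$ lies in a
translation-invariant space of dimension at most $CL^3$. On such a space
$\sup|\cdot|^2\leq CL^3\|\cdot\|^2$. Hence $\|w_\chi\|^2\leq CL^3\|\Phi\|^2$.

(c) Let $\sJ_1$ be the self-adjoint generator of rotations about $e_1$. We first show that
$\|\sJ_1u^\ell\|^2\leq Cd_\ell$. The operator $2\sJ_1$ is the sum of the raising and lowering
operators. For $\ell+m$ odd and $|m|<\ell$, let $\alpha^2=(\ell+m)(\ell-m+1)$ and
$\alpha'^2=(\ell-m)(\ell+m+1)$. The coefficient of $Y_{\ell m}$ in $\sJ_1u^\ell$ is
$\alpha/\nu_{\ell,m-1}+\alpha'/\nu_{\ell,m+1}$, and the other coefficients vanish. The zonal
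harmonic $\delta^\ell=\sum_m\nu_{\ell m}Y_{\ell m}$ is invariant under rotations about $e_1$,
so $\alpha\nu_{\ell,m-1}+\alpha'\nu_{\ell,m+1}=0$. The coefficient is therefore
\[\frac{\alpha^2-\alpha'^2}{\alpha\nu_{\ell,m-1}}=\frac{2m}{\alpha\nu_{\ell,m-1}}.\]
By \eqref{eq:nu}, $\nu_{\ell,m-1}^2\geq d_\ell/(\sqrt6\,\alpha)$. So the squared coefficient is at
most $C\ell/\sqrt{\ell^2-m^2}$, and these sum to at most $C\ell$.

By Schur orthogonality,
$\int|\langle h,Qv\rangle|^2dQ=\sum_\ell\|\Pi_\ell h\|^2\|\Pi_\ell v\|^2/d_\ell$. This is at
most $CL^{-4}\|h\|^2$ for both $v=u_L$ and $v=\sJ_1u_L$. Let
$h^*(x)=\sup\{|\langle h,Qu_L\rangle|:Qe_1=x\}$. The Sobolev inequality on each circle
$\{Q:Qe_1=x\}$ gives $\|h^*\|^2\leq CL^{-4}\|h\|^2$. Since
$|W_Qh(\psi)|\leq h^*(Qx_\psi)$, the claim follows from \eqref{eq:pair}.
\end{proof}

\subsection{The normalization}

Let $\ch_\ell(Q)=\sin((\ell+\frac12)\theta)/\sin(\theta/2)$ be the character of $V_\ell$, where
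$\theta$ is the angle of $Q$. Put
\[\tau_\ell(Q)=\frac2{d_\ell}\sum_{m\equiv\ell}\langle QY_{\ell m},Y_{\ell m}\rangle
=\frac{\ch_\ell(Q)+(-1)^\ell\ch_\ell(Qz_\pi)}{d_\ell}.\]
Expanding $u^\ell$ gives $\cV_L[(\Pi_\ell)_R](Q)=k_\ell d_\ell\tau_\ell(R^{-1}Q)$. Hence
$\kappa_L=\sum_\ell k_\ell d_\ell\tau_\ell$. Writing $k'_\ell$ for the weights at level $L'$ and
$I$ for $(I_L)_R$ at $R=\Id$,
\begin{equation}\label{eq:Dformula}
D_\ell=k_\ell'\int w_\chi[I,I](Q)\,\tau_\ell(Q)\,dQ,\qquad
D_\ell^0=k_\ell'\int\kappa_L(Q)^2\tau_\ell(Q)\,dQ.
\end{equation}

For $\varrho\geq1$, let $G_\varrho$ be the set of rotations within angle $\varrho/L$ of $\Id$ or
$z_\pi$. It has measure at most $C\varrho^3/L^3$. The character formula gives
\begin{equation}\label{eq:decay}
|\tau_\ell|+|\kappa_L|\leq C/\varrho\quad\text{outside }G_\varrho,\qquad\ell\in B_L\cup B_{L'}.
\end{equation}
Regard $\phi$ as a radial function on $\R^3$, with transform
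$\hat\phi(\omega)=\int\phi(J)e^{i\omega\cdot J}dJ=O(1/|\omega|)$. As $L\to\infty$, uniformly in
$|\omega|\leq\varrho$ and $\ell\in B_L\cup B_{L'}$,
\begin{equation}\label{eq:local}
\tau_\ell(e^{\omega/L})=\frac{\sin(\ell|\omega|/L)}{\ell|\omega|/L}+o(1),\qquad
\kappa_L(e^{\omega/L})\to\hat\phi(\omega),\qquad\kappa_L(e^{\omega/L}z_\pi)\to0.
\end{equation}
The second limit is a Riemann sum. In the third, the terms $k_\ell\ch_\ell(e^{\omega/L}z_\pi)$ sum
to $O(1/L)$. The terms $k_\ell\ch_\ell(e^{\omega/L})$ form a sequence of total variation $O(1/L)$
and are summed with alternating signs. In these coordinates, Haar measure is
$(1+o(1))\,d\omega/(8\pi^2L^3)$.

\begin{proof}[Proof of Lemma \ref{lem:D}]
By Lemma \ref{lem:filter}(a), $\int\kappa_L^2\leq CL^{-3}$. Since $|\tau_\ell|\leq2$, this gives the
upper bound on $D_\ell^0$. Insert \eqref{eq:decay} and \eqref{eq:local} in \eqref{eq:Dformula}, and
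let $L\to\infty$ and then $\varrho\to\infty$. Fourier inversion gives, uniformly in $\ell$ and $L'$,
\begin{equation}\label{eq:Dlimit}
D_\ell^0=k_\ell'L^{-3}\big(\pi\,(\phi*\phi)(\ell/L)+o(1)\big).
\end{equation}
The convolution is on $\R^3$. It is continuous and positive on the ball of radius $3/2$. This gives
the lower bound for large $L$.

For the finitely many remaining types it suffices to show $D_\ell^0>0$. The integral
$\int\tau_{\ell_1}\tau_{\ell_2}\tau_\ell$ is a positive multiple of the sum of the squared Wigner
$3j$ symbols over $m_1\equiv\ell_1$, $m_2\equiv\ell_2$, $m\equiv\ell$. So it is nonnegative. It is
positive if one of the three degrees is the sum of the other two, because the symbol of the extreme
weights is then nonzero. For $L\geq2$ and $\eta\leq\frac13$, every $\ell\leq2L$ is a sum or a
difference of two elements of $B_L$. Hence $D_\ell^0>0$.

Finally, $D_\ell^0-D_\ell=k_\ell'\int\tilde w\tau_\ell$ with $\tilde w=w_{1-\chi}[I,I]$. The function
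$1-\chi=\cos^{2M}$ has nonnegative Fourier coefficients $a_j$ that sum to $1$, and
\[\tilde w=\sum_ja_j\,\cV_L(e^{ij\psi}I)\,\cV_L(e^{-ij\psi}I).\]
So $\int|\tilde w|\leq CL^{-3}$ by Lemma \ref{lem:filter}(a). Also
$|\langle I(\psi),Qz_\psi u_L\rangle|\leq C$, so $\sup|\tilde w|\leq CM^{-1/2}$. Splitting the
integral over $G_\varrho$ and its complement gives
$L^5|D_\ell-D_\ell^0|\leq C(\varrho^3M^{-1/2}+1/\varrho)$ for every $\varrho\geq1$.
\end{proof}

\subsection{Sampling error}

For a standard Gaussian vector $f$, linear maps $T,B$, and a fixed vector $Z$,
\begin{equation}\label{eq:var}
\Var\langle Tf+Z,Bf\rangle\leq2\|B^*T\|^2+\|B^*Z\|^2\leq2\,\E\|B^*(Tf+Z)\|^2.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:step}]
Note that $\vartheta\geq1$. Fix the orientation $R$ of one image. Then $g_1$ and $g_2$ are
independent, with means $\bar T_{1,R}$ and $\bar T_{2,R}$. Let $\xi_i=g_i-\bar T_{i,R}$. Let $h_i$ be
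distributed as $\hat f_s$ for a uniformly random $s\in\cS_i$, so that $\E\|h_i\|^2\leq CL^2$. By
\eqref{eq:var}, \eqref{eq:slice}, and the covariance bound for \eqref{eq:ring}, every
$b\in L^2(\T;H)$ satisfies
\begin{equation}\label{eq:cov}
\E|\langle\xi_i,b\rangle|^2\leq C\vartheta\bar\sigma^2\,\E\int|\langle h_i,b(\psi)\rangle|^2d\psi.
\end{equation}

Expand $w=w_\chi[g_1,g_2]$ by bilinearity. By \eqref{eq:pair} and Lemma \ref{lem:filter}(b),
\[\E_R\|w_\chi[\bar T_{1,R},\bar T_{2,R}]\|^2\leq CL^{-7}\|\bar T_1\|^2\|\bar T_2\|^2\leq CL^{-3}.\]
Apply \eqref{eq:cov} to each factor in turn, with $h_1,h_2$ independent, and then Lemma
\ref{lem:filter}(c):
\begin{align*}
\E\|w_\chi[\xi_1,\xi_2]\|^2&\leq C\vartheta^2\bar\sigma^4\,\E\iiint\chi(\psi_1-\psi_2)^2\,
W_Qh_1(\psi_1)^2\,W_Qh_2(\psi_2)^2\,d\psi_1d\psi_2dQ\\
&\leq C\vartheta^2\bar\sigma^4L^{-4}.
\end{align*}
For a mixed term, expand $\chi$ in its Fourier series:
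\[w_\chi[\bar T_{1,R},\xi_2]=\sum_j\hat\chi_j\,\cV_L(e^{ij\psi}\bar T_{1,R})\,\cV_L(e^{-ij\psi}\xi_2).\]
By \eqref{eq:cov} and Lemma \ref{lem:filter}(a), the second factor has mean square at most
$C\vartheta\bar\sigma^2L^{-1}$ at every $Q$ and $R$. The first has
$\E_R\|\cdot\|^2\leq CL^{-3}$. So each mixed term contributes at most
$C\vartheta\bar\sigma^2L^{-4}$. By Lemmas \ref{lem:filter}(a) and \ref{lem:D},
$\|A\|^2\leq CL^5\|w\|^2$. Therefore
\begin{equation}\label{eq:A}
\E\|A\|^2\leq C\vartheta^2(L^2+L\bar\sigma^4).
\end{equation}

The noise $\eps_r$ is centered and independent of $A$, so
$\E\|Z_r'\|^2\leq2r\sigma_r^2\,\E\|A\|^2/n$. This proves \eqref{eq:stepZ}.

Let $\tilde T_i$ be the operator with kernel $S^{-1}\sum_{s\in\cS_i}f_s(x)\hat f_s$. Given the
reference shells, $T'$ is an average of $n$ independent terms with mean
$\cQ(\tilde T_1,\tilde T_2)$. By \eqref{eq:slice},
\[\E\big\|\big(T'-\cQ(\tilde T_1,\tilde T_2)\big)\Pi_{\leq r}\big\|^2\leq4r\,\E\|A\|^2/n.\]
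Next, $\tilde T_{i,R}$ is $g_i$ with the noise set to zero. So the bounds above for the three terms
involving $\xi_i$ apply with $\bar\sigma=1$. With \eqref{eq:back} they give
\begin{equation}\label{eq:crosstalk}
\E\|\cQ(\tilde T_1,\tilde T_2)-\cQ(\bar T_1,\bar T_2)\|^2\leq C\vartheta^2L.
\end{equation}
This proves \eqref{eq:stepT}.

For the last claim, allow constants to depend on $L$ and $\vartheta$. We improve the right side of
\eqref{eq:crosstalk} to $CS^{-1/2}$. By symmetry it suffices to bound $\E\|\cQ(\Xi,T_2)\|^2$, where
$\Xi=\tilde T_1-\bar T_1$ and $T_2\in\{\tilde T_2,\bar T_2\}$ is independent of $\Xi$.

For a scalar or vector function $h$ on $\Sph$, write $h^m(R)=\int h(Rx_\psi)e^{im\psi}d\psi$. Since
$\chi$ is a trigonometric polynomial, each coordinate of $\cQ(\Xi,T_2)h$ is a fixed finite linear
combination of integrals
\[\int\Xi^{m_1}(R)\,T_2^{m_2}(R)\,h^{m_3}(R)\,dR.\]
Here the $m_i$ are bounded, and $\Xi^{m_1},T_2^{m_2}$ now denote single coordinates. By
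\eqref{eq:cov} with $\bar\sigma=1$, $\E|\Xi^{m_1}(R)|^2\leq C$ for each $R$, and
$\E\|T_2^{m_2}\|^2\leq C$. Let $h$ run over an orthonormal basis of spherical harmonics. By Schur
orthogonality, the functions $h^m$ are orthogonal in $L^2(G)$. For $h\in V_\ell$ their squared norm
is $\nu_{\ell m}^2/d_\ell$, which is at most $\min(1,C/(\ell+1))$ by \eqref{eq:nu}.

By Bessel's inequality, the $h$ of degree above $\sqrt S$ contribute at most
$CS^{-1/2}\,\E\|\Xi^{m_1}T_2^{m_2}\|^2\leq CS^{-1/2}$. For the others, note that for fixed
$\Phi\in L^2(G)$ the functional $f\mapsto\int f^{m_1}\Phi$ has norm at most $\|\Phi\|$. Hence
\eqref{eq:var} gives $\E|\int\Xi^{m_1}\Phi|^2\leq C\|\Phi\|^2/S$. Take $\Phi=T_2^{m_2}h^{m_3}$. By
\eqref{eq:slice}, the sum of $|h^{m_3}(R)|^2$ over $h$ of degree at most $\sqrt S$ is at most
$4\sqrt S$. So these $h$ also contribute at most $CS^{-1/2}$.
\end{proof}

\subsection{The low phase}\label{app:low}

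The first initial step estimates degree $1$ from the second moment. Define
\[\mathsf C(y,y')=\frac{3\pi}2\iint|\sin(\psi_1-\psi_2)|\cos(\psi_1-\psi_2)\,
y(\psi_1)y'(\psi_2)\,d\psi_1d\psi_2.\]
The kernel of $\Pi_1$ is $3\,x\cdot x'$, so \eqref{eq:pair} gives
$\E_R\,\mathsf C(P_Rh,P_Rh')=\langle\Pi_1h,\Pi_1h'\rangle$. Take three reference shells
$s_1,s_2,s_3$. Let $\hat\Sigma_{ij}$ be the batch average of $\mathsf C(y_{s_i},y_{s_j})$, minus the
known noise bias when $i=j$. Identify $V_1$ with $\R^3$. For any other shell $r$, output
\begin{equation}\label{eq:init}
\hat\Sigma^{-1/2}\Big(\avg_{\text{batch}}\mathsf C(y_{s_i},y_r)\Big)_{i=1}^3\in V_1,
\end{equation}
or zero if $\hat\Sigma$ is not positive definite.

The second initial step is the update of Section \ref{sec:update} with $L=1$ and $L'=2$, keeping only
the output of degree $2$. Its references are estimated by \eqref{eq:init}. Since $2=1+1$, the proof of
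Lemma \ref{lem:D} gives $D_2>0$ for large $M$. Then \eqref{eq:bilinear} and Lemma \ref{lem:step} hold
for this step, with $\cQ(\Pi_1,\Pi_1)=\Pi_2$. The estimate at level $2$ is the sum of its output and
\eqref{eq:init}.

\begin{proof}[Proof of Lemma \ref{lem:low}]
Let $\mathsf A$ be the $3\times3$ matrix with rows $\Pi_1f_{s_i}$, and let
$\Sigma=\mathsf A\mathsf A^\top$. It is almost surely invertible, and its law does not depend on any
parameter. The matrix $U=\Sigma^{-1/2}\mathsf A$ is orthogonal. The estimate \eqref{eq:init} has the
form $Tf_r+Z_r$. For $r\leq2r_0$, the batch averages have mean squared error at most
$C(r_0)\,b_t/n_t\leq C(r_0)/C_0$, by \eqref{eq:batch}. So for fixed $r_0$, as $C_0\to\infty$, we have
$T\Pi_{\leq2r_0}\to U\Pi_1$ and $Z_r\to0$ in probability, uniformly in $K$ and $\sigma$.

The number of remaining low steps, and their ratios $\vartheta$, are bounded in terms of $L_*$. By
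equivariance we may multiply their inputs by $U^{-1}$. By \eqref{eq:bilinear}, each step multiplies a
small error in the operator by at most a constant. By the last claim of Lemma \ref{lem:step} and
\eqref{eq:batch}, it adds an error, and produces noise, of conditional mean square at most
$C(L_*)\,r_0^{-1/2}+C(L_*,r_0)/C_0$. The lemma follows from Markov's inequality at each step, taking
$r_0$ large and then $C_0$ large.
\end{proof}

\section{Proofs for the spectral gap}\label{app:gap}

\subsection{The Gaussian inequality}

\begin{proof}[Proof of Lemma \ref{lem:gauss}]
Let $\cX$ be the space of square-integrable functions of $J$ and the plane spanned by $\bn,J$. Let
$\Pi_\cX$ be the projection onto it, a conditional expectation. The plane is uniform, and
$\zeta=J/|J|$ is uniform on its unit circle. Given the plane and $J$, the angle $\theta$ from $\zeta$
to $\bn$ has density $\frac\pi2|\sin\theta|$ with respect to the uniform law. The $k$th Fourier
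coefficient of this density is $1/(1-k^2)$ for even $k$, and zero for odd $k$.

Let $\sH_k$ be the projection onto Hermite polynomials of degree $k$ in $J$, at fixed $\bn$. By
Mehler's formula, the left side of the lemma equals
\begin{equation}\label{eq:mehler}
\sum_{k\geq0}2^{1-k}\|\sH_ka\|^2.
\end{equation}
The even and odd parts of $a$ under $J\mapsto-J$ both satisfy the hypotheses, and we treat them
separately.

\emph{Even part.} Let $b(\bn)$ have mean zero, and let $b^\circ$ be its average over the great circle
of the plane. This averaging acts on degree $\ell$ by the Legendre value $P_\ell(0)$, which has modulus
at most $\frac12$ for $\ell\geq1$. So $\|b^\circ\|^2\leq\frac14\|b\|^2$. Expanding $b$ in a Fourier
series on each great circle gives
\[\|\Pi_\cX b\|^2\leq\|b^\circ\|^2+\tfrac19\big(\|b\|^2-\|b^\circ\|^2\big)\leq\tfrac13\|b\|^2.\]
Write $a=a_0+a_1$ with $a_0=\E[a\mid\bn,\zeta]$. Then $a_0\in\cX$ has mean zero, and
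$b=\sH_0a=\sH_0a_0$ satisfies $\|b\|^2=\langle a_0,\Pi_\cX b\rangle$. Hence
$\|\sH_0a\|^2\leq\frac13\|a_0\|^2$.

The Hermite polynomials of degree $2$ are spanned by $|J|^2-3$, which is orthogonal to $a_0$, and by
the functions $|J|^2Y_{2m}(\zeta)$. Since $(\E|J|^2)^2/\E|J|^4=\frac35$, we get
$\|\sH_2a_0\|^2\leq\frac35\|a_0-\sH_0a_0\|^2$. Thus
$\|\sH_{\geq4}a_0\|^2\geq\frac25\cdot\frac23\|a_0\|^2$, and
$\|\sH_{\geq4}a\|^2\geq\frac2{15}\|a_0\|^2-\|a_1\|^2$. So \eqref{eq:mehler} is at most
\[\tfrac12\|a\|^2+\tfrac32\|\sH_0a\|^2-\tfrac38\|\sH_{\geq4}a\|^2
\leq\tfrac{19}{20}\|a_0\|^2+\tfrac78\|a_1\|^2\leq\tfrac{19}{20}\|a\|^2.\]

\emph{Odd part.} Write $b=\sH_1a=\omega(\bn)\cdot J$. Then $\|b\|^2=\E|\omega(\bn)|^2$, and
$\E\,\omega(\bn)=0$ because $a\perp J_i$. Let $\bn'$ be a conditionally independent copy of $\bn$ given
$J$ and the plane. Then
\[\|b\|^2-\|\Pi_\cX b\|^2=\tfrac12\,\E\big|(\omega(\bn)-\omega(\bn'))\cdot J\big|^2.\]
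Given the plane, the angular positions $\alpha,\alpha',\theta$ of $\bn,\bn',\zeta$ have density
$\frac{\pi^2}4|\sin(\theta-\alpha)\sin(\theta-\alpha')|$. By compactness, the integral of this density
against $|v\cdot\zeta|^2$ over $\theta$ is at least $c|v\cdot\bn|^2$, for all $v,\alpha,\alpha'$. By
\eqref{eq:pair}, two independent uniform points of a uniform great circle have density at least
$2/\pi$ with respect to two independent uniform points of $\Sph$. So, with $\bn,\bn'$ now independent
and uniform on $\Sph$,
\[\|b\|^2-\|\Pi_\cX b\|^2\geq c\,\E\big|(\omega(\bn)-\omega(\bn'))\cdot\bn\big|^2
\geq c\,\E|\omega(\bn')\cdot\bn|^2=\tfrac c3\|b\|^2.\]
The second inequality uses $\E\,\omega(\bn')=0$. Since $\|b\|^2=\langle a,\Pi_\cX b\rangle$, we get
$\|b\|^2\leq(1-c/3)\|a\|^2$. So \eqref{eq:mehler} is at most
$\|b\|^2+\frac14(\|a\|^2-\|b\|^2)\leq(1-c/4)\|a\|^2$.
\end{proof}

\subsection{Convergence of the spectrum}

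\begin{proof}[Proof of Lemma \ref{lem:limit}]
We complexify all spaces. Constants depend only on $\eta$, and $o(1)$ refers to $L\to\infty$ with
$\eta$ and $\varrho$ fixed.

\emph{Step 1: Localization.} Let $\mathcal K=L^2(G\times\{\omega\in\R^3:|\omega|\leq\varrho\})$, with
Lebesgue measure in $\omega$. Define $\cA_L:(\cH_L,\langle\cdot,\cdot\rangle_L)\to\mathcal K$ and an
orthogonal projection $\cP$ on $\mathcal K$ by
\[\cA_LE(R,\omega)=\langle E(Re_1),Re^{\omega/L}u_L\rangle,\qquad
\cP b(R,\omega)=\int b(Rz_\psi,z_\psi^{-1}\omega)\,d\psi.\]
Since $e^{\omega/L}z_\psi=z_\psi e^{z_\psi^{-1}\omega/L}$, we have
$\cV_LE_R(Re^{\omega/L})=\cP\cA_LE(R,\omega)$. By Lemma \ref{lem:filter}(a),
$L^3\,\E_R\|\cV_LE_R\|^2\leq C\|E\|_L^2$. Inserting \eqref{eq:decay} and \eqref{eq:local} in
\eqref{eq:form} therefore gives
\begin{equation}\label{eq:factor}
\|\cL^0-\cA_L^*\cM\cA_L\|_\op\leq C/\varrho+o(1),\qquad\cM=\frac1{4\pi^2}\,\cP\hat\phi\,\cP,
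\end{equation}
where $\hat\phi$ acts by multiplication. The operator $\cM$ does not depend on $L$.

\emph{Step 2: Convergence of $\cA_L\cA_L^*$.} Let $v_\gamma$ be the rotation by $\gamma$ about $e_1$.
Computing the adjoint gives
\begin{gather*}
\cA_L\cA_L^*b(R,\omega)=\iint\Gamma_L(\omega,\gamma,\omega')\,b(Rv_\gamma,\omega')\,d\gamma\,d\omega',\\
\Gamma_L=L^{-3}\sum_{\ell\in B_L}\frac{k_\ell^2}{D_\ell^0}\,
\langle v_\gamma e^{\omega'/L}u^\ell,\,e^{\omega/L}u^\ell\rangle.
\end{gather*}
The kernels $\Gamma_L$ are uniformly bounded. We compute their pointwise limit.

Let $\sJ=(\sJ_1,\sJ_2,\sJ_3)$ be the self-adjoint generators on $V_\ell$, so that $e^\omega$ acts as
$e^{-i\omega\cdot\sJ}$. Let $\zeta$ be uniform on the unit circle of $e_1^\perp$. For continuous
functions $\varphi_1,\ldots,\varphi_k$ and vectors $\omega_1,\ldots,\omega_k$, as $\ell\to\infty$,
\begin{equation}\label{eq:classical}
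\frac1{d_\ell}\Big\langle\prod_i\varphi_i(\omega_i\cdot\sJ/\ell)\,\delta^\ell,\ \delta^\ell\Big\rangle
\to\E\prod_i\varphi_i(\omega_i\cdot\zeta).
\end{equation}
Indeed, by uniform approximation it suffices to treat monomials in $\sJ_1/\ell$ and
$(\sJ_2\pm i\sJ_3)/\ell$. The vector $\delta^\ell$ has weight zero for $\sJ_1$ and squared norm $d_\ell$.
A monomial with equally many raising and lowering factors and no factor $\sJ_1$ therefore gives limit
$1$, and every other monomial gives limit $0$. These are the moments of $\zeta$.

Put $\varpi(\zeta)=\frac\pi2\sqrt{1-\zeta_3^2}$. By Proposition \ref{prop:nu},
$u^\ell=\frac\pi2\sqrt{1-(\sJ_3/\ell)^2}\,\delta^\ell+o(\sqrt{d_\ell})$. The rotation $v_\gamma$ fixes
$\delta^\ell$ and conjugates $\omega\cdot\sJ$ to $(v_\gamma\omega)\cdot\sJ$. So \eqref{eq:classical} and
\eqref{eq:Dlimit} show that $\Gamma_L$ converges pointwise to
\[\Gamma_\infty=\int_{\eta^2}^1\frac{4\pi t^2\phi(t)}{\pi(\phi*\phi)(t)}\,
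\E\Big[\varpi(\zeta)\,\varpi(v_\gamma^{-1}\zeta)\,
e^{it\omega\cdot\zeta-it\omega'\cdot v_\gamma^{-1}\zeta}\Big]\,dt.\]
The operator $\cA_L\cA_L^*$ acts separately, and by the same kernel, on each fiber $\{Re_1=x\}$. By
bounded convergence it converges in Hilbert--Schmidt norm on a fiber, and hence in operator norm on
$\mathcal K$.

The limit is $\cA_\infty\cA_\infty^*$ for the following operator. Let $\cH_\infty$ be the space of
functions $a(x,J)$, for $x\in\Sph$ and $J\perp x$ with $\eta^2\leq|J|\leq1$, under the norm
\[\|a\|^2=\int4\pi t^2\cdot\pi\phi(t)(\phi*\phi)(t)\ \E_{R,\zeta}|a(Re_1,tR\zeta)|^2\,dt.\]
Then set
\[\cA_\infty a(R,\omega)=\int4\pi t^2\phi(t)\ \E_\zeta\Big[a(Re_1,tR\zeta)\,\varpi(\zeta)\,
e^{it\omega\cdot\zeta}\Big]\,dt.\]

By polar decomposition, $\cA^*\cM\cA$ and $(\cA\cA^*)^{1/2}\cM(\cA\cA^*)^{1/2}$ are unitarily equivalent
up to zero summands, for any bounded $\cA$. The square root is norm-continuous, and $\mu_5$ is Lipschitz
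in operator norm. Hence $\max(\mu_5,0)$ for $\cA_L^*\cM\cA_L$ converges to its value for
$\cA_\infty^*\cM\cA_\infty$. The same holds for the negative part of the bottom of the spectrum.

\emph{Step 3: The limiting form.} Let $\bar a(\bn,J)$ be the average of $a(x,J)$ over the two unit
vectors $x$ orthogonal to $\bn$ and $J$. It depends on $\bn$ only through the plane spanned by $\bn$ and
$J$. Under the weight $\varpi(\zeta)$, the coordinate $\zeta_3$ is uniform on $[-1,1]$. So $z_\psi\zeta$
is uniform on $\Sph$ for uniform $\psi$. Given this vector, $x_\psi$ is equally likely to be either unit
vector orthogonal to it and to $e_3$. Therefore
\[\cP\cA_\infty a(R,\omega)=\int_{\R^3}\phi(J)\,\bar a(Re_3,J)\,e^{i(R\omega)\cdot J}\,dJ.\]
By Jensen's inequality and by Plancherel's theorem, respectively,
\begin{align}
\|a\|^2&\geq\pi\,\E_\bn\iint\phi(J)\phi(J')\phi(J-J')\,|\bar a(\bn,J)|^2\,dJ\,dJ',\label{eq:norm}\\
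\langle\cA_\infty a,\cM\cA_\infty a\rangle&=2\pi\,\E_\bn\iint\phi(J)\phi(J')\phi(J-J')\,
\bar a(\bn,J)\overline{\bar a(\bn,J')}\,dJ\,dJ'+O(\|a\|^2/\varrho).\label{eq:limform}
\end{align}
The error term comes from $|\omega|>\varrho$, where $|\hat\phi|\leq C/\varrho$.

\emph{Step 4: Comparison with the Gaussian law.} Let $\mathsf B=\{\eta^2\leq|J|\leq1\}$, and extend
$\bar a$ by zero outside $\mathsf B$. Without the indicators in $\phi$, the measure
$\pi\phi(J)\phi(J')\phi(J-J')\,dJ\,dJ'$ is a multiple $\mathsf z$ of a Gaussian law. After rescaling, this
is the law in Lemma \ref{lem:gauss}. Given $J$, both $J'$ and $J-J'$ have law
$\mathcal N(J/2,\frac12\eta^2\Id)$. For $J\in\mathsf B$, each lies outside $\mathsf B$ with conditional
probability at most $\epsilon_\eta$, where $\epsilon_\eta\to0$ as $\eta\to0$.

So \eqref{eq:norm} gives $\|a\|^2\geq\mathsf z(1-2\epsilon_\eta)\E|\bar a|^2$. By Cauchy--Schwarz, the main
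term of \eqref{eq:limform} differs from $2\mathsf z\,\E[\bar a(\bn,J)\overline{\bar a(\bn,J')}]$ by at most
$2\mathsf z\epsilon_\eta\E|\bar a|^2$. The Gaussian form is nonnegative by \eqref{eq:mehler}. It is bounded
by Lemma \ref{lem:gauss} when $\bar a\perp1,J_1,J_2,J_3$, which is a condition of codimension at most $4$ on
$a$. Hence
\[\mu_5(\cA_\infty^*\cM\cA_\infty)\leq\frac{1-c_*+2\epsilon_\eta}{1-2\epsilon_\eta}+\frac C\varrho,\qquad
\cA_\infty^*\cM\cA_\infty\succeq-\frac{2\epsilon_\eta}{1-2\epsilon_\eta}-\frac C\varrho.\]
Choose $\eta$ small, then $\varrho$ large, then $L_{\mathrm{gap}}$ large. The lemma follows from Step 2 and
\eqref{eq:factor}.
\end{proof}

\section{Proofs for the lower bounds}\label{app:lower}

\begin{proof}[Proof of Lemma \ref{lem:KL}]
Divide the image by $\sigma$. It becomes $X_Rf$ plus standard Gaussian noise, where $X_Rf$ has entries
$f_r(Rx_{2\pi j/d_r})/((r+1)\sigma_r)$. Let $f=e^{\epsilon\Omega}g$. If $R$ is observed, the divergence is
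\[\frac12\E_R\|X_R(f-g)\|^2=\frac12\sum_r\frac{d_r\|f_r-g_r\|^2}{(r+1)^2\sigma_r^2}.\]
Its expectation over $g$ is at most $C\epsilon^2\sum_rr/\sigma_r^2\leq C\epsilon^2K^2/\sigma^2$. Hiding $R$
can only decrease the divergence. This proves the first bound.

Now suppose $\sigma^2\geq c_0K^2$. The components of degree zero of $f$ and $g$ agree, and they only
translate both laws. We delete them, so that $\E_RX_R=0$. Let $\sM_k(f)=\E_R(X_Rf)^{\otimes k}$ and
$\lambda(g)=\E_R\|X_Rg\|^2$. By Jensen's inequality, $p_g\geq e^{-\lambda(g)/2}\varphi$, where $\varphi$ is the
standard Gaussian density. As in \citet{bandeira2020},
\[D_\KL(p_f\|p_g)\leq e^{\lambda(g)/2}\int\frac{(p_f-p_g)^2}\varphi
=e^{\lambda(g)/2}\sum_{k\geq1}\frac{\|\sM_k(f)-\sM_k(g)\|^2}{k!}.\]
By Schur orthogonality, $\sM_2(g)$ and $\lambda(g)$ depend only on the inner products
$\langle\Pi_\ell g_r,\Pi_\ell g_{r'}\rangle$. These are constant along the path $f^t=e^{t\Omega}g$. So the terms
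$k=1,2$ vanish.

For independent uniform $R,R'$, define
\[\rho=\langle X_Rf^t,X_{R'}f^t\rangle,\qquad\rho_\Omega=\langle X_R\Omega f^t,X_{R'}\Omega f^t\rangle.\]
Differentiating the tensor power gives
$\|\partial_t\sM_k(f^t)\|^2\leq k^2\,\E_{R,R'}[\rho_\Omega\rho^{k-1}]$. Each $f^t$ has the law of $g$. By
Cauchy--Schwarz over $t\in[0,\epsilon]$,
\begin{equation}\label{eq:KLpath}
\E_gD_\KL(p_f\|p_g)\leq\epsilon^2\,\E_g\Big[e^{\lambda(g)/2}\,\E_{R,R'}\big[\rho_\Omega\Psi(\rho)\big]\Big],
\qquad\Psi(s)=\sum_{k\geq3}\frac{k^2s^{k-1}}{k!},
\end{equation}
with $\rho,\rho_\Omega$ evaluated at $t=0$. Note that $|\Psi(s)|\leq\frac32s^2e^{|s|}$.

Let $\mu(R,R')$ and $\mu_\Omega(R,R')$ be the means of $\rho$ and $\rho_\Omega$ over $g$. Since
$\Omega\Omega^\top\preceq\Id$, the kernel $\mu-\mu_\Omega$ is positive semidefinite on $G\times G$. So is
$\Psi(\rho)$ for each $g$, and hence so is their product. Replacing $\rho_\Omega$ by
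$\mu+(\rho_\Omega-\mu_\Omega)$ therefore only increases \eqref{eq:KLpath}.

By \eqref{eq:slice}, ring $r$ of $X_Rg$, and of $X_R\Omega g$, has covariance at most $C\sigma_r^{-2}\Id$, and the
rings are independent. So for fixed $R,R'$, both $\rho$ and $\rho_\Omega$ have variance at most
$C\sum_rr/\sigma_r^4\leq CK^2/\sigma^4$, using $\beta<\frac12$. They are Gaussian quadratic forms, so their
higher central moments are comparable. The covariance of $X_Rg$ has bounded trace and operator norm $O(1/K)$.
Hence $e^{\lambda(g)/2+|\rho|}$ has bounded second moment for large $K$. H\"older's inequality now gives
\begin{equation}\label{eq:KLmu}
\E_gD_\KL(p_f\|p_g)\leq C\epsilon^2\,\E_{R,R'}\big(|\mu|+K/\sigma^2\big)^3.
\end{equation}

It remains to bound $\mu$ in $L^3$. With $Q=R^{-1}R'$ and the Legendre polynomials $P_\ell$,
\[\mu=\sum_r\frac{d_r}{\sigma_r^2}\int\mathsf k_r(x_\psi\cdot Qx_\psi)\,d\psi,\qquad
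\mathsf k_r=\frac1{(r+1)^2}\sum_{\ell=1}^rd_\ell P_\ell=\frac{P_r^{(1,0)}}{r+1}-\frac1{(r+1)^2}.\]
The sum over pixels equals this integral because the integrand has degree less than $d_r$. By
\citet[Theorem 7.32.2]{szego1975}, for $\alpha,\alpha'\in\{0,1\}$ the Jacobi polynomials satisfy
$|P_r^{(\alpha,\alpha')}(\cos\theta)|\leq Cr^\alpha(1+r\theta)^{-\alpha-1/2}$ on $[0,\pi/2]$. Combined with
$P_r^{(1,0)}(-s)=(-1)^rP_r^{(0,1)}(s)$, this gives
\[|\mathsf k_r(\cos\theta)|\leq C(1+r\theta)^{-3/2}+C/r\qquad\text{for }\theta\in[0,\pi].\]
Let $Q$ have angle $\gamma$ and axis $v$ with azimuth $\psi_0$. The angle between $x_\psi$ and $Qx_\psi$ is at least
$c\gamma(|v_3|+|\sin(\psi-\psi_0)|)$. Thus
\[\int|\mathsf k_r(x_\psi\cdot Qx_\psi)|\,d\psi\leq C\min\Big(1,\ \frac{(1+r\gamma|v_3|)^{-1/2}}{r\gamma}\Big)
+\frac Cr.\]
Under Haar measure, $v_3$ is uniform and $\gamma$ is independent of it with density at most $C\gamma^2$. So the
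third moment of the first term is at most $C\int\gamma^2\min(1,(r\gamma)^{-4})\,d\gamma\leq Cr^{-3}$. By
Minkowski's inequality and $\beta<\frac12$,
\[\|\mu\|_{L^3}\leq C\sum_r\sigma_r^{-2}\leq CK/\sigma^2.\]
Inserting this in \eqref{eq:KLmu} proves the second bound.
\end{proof}

\end{document}
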